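\documentclass[11pt, leqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[KPZ Fluctuations of KPP Fronts in a Random Medium]{KPZ Fluctuations of Nonlocal and Local KPP Fronts in a Weakly Random Planar Medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B40, 35B27, 35K57, 35R09, 60H15, 60K37}
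\keywords{KPP equation, random media, approximate correctors, KPZ equation, Bramson delay}

\begin{document}
\begin{abstract}
We study a Kolmogorov-Petrovskii-Piskunov (KPP) equation in the plane, with nonlocal or local diffusion, whose growth rate is a time-independent random perturbation of size $\sigma$ of a constant. We prove that at times of order $\sigma^{-4}$ the solution is uniformly close to a shift of the critical traveling wave. After a linear drift and Bramson's logarithmic delay are removed, the shift converges in law to the solution of the Kardar-Parisi-Zhang (KPZ) equation. The proof constructs approximate correctors, finds their scaling limit, and shows that they locate the front with an error that tends to zero.
\end{abstract}
\maketitle

\section{Introduction}
This paper describes the fluctuations of fronts for the reaction-diffusion equation
\begin{equation}\label{eq}
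u_t-\cL u-(1+\sigma\xi(x))f(u)=0\quad\text{in }\R^2\times(0,\infty).
\end{equation}
Here $\cL$ is either the nonlocal diffusion $\int J(y)[u(x-y)-u(x)]\,dy$ or the Laplacian, $f$ is a KPP nonlinearity such as $u(1-u)$, $\xi$ is a bounded random field that does not depend on time, and $\sigma>0$ is small.

To leading order, fronts in heterogeneous media are governed by homogenization. Y.~Zhang proved that in the scaling $(x,t)\mapsto(x/\varepsilon,t/\varepsilon)$ nonlocal KPP fronts follow a deterministic Hamilton-Jacobi equation, both in almost periodic media \cite{Z1} and in stationary ergodic media \cite{Z2}. The local theory goes back to \cite{ES, MS, LS}. These results place the front at time $t$ within $o(t)$, and the randomness of the medium is invisible at that precision. The remainder is expected to be governed by the KPZ equation \cite{KPZ}. For reaction fronts in disordered media this prediction rests on simulations and formal expansions \cite{Pr} and on experiments \cite{At}.

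Our main result, Theorem \ref{main}, proves the prediction for \eqref{eq} in the weak disorder limit. For $\cL=\Delta$ and step-like initial data it states that
\begin{equation}\label{intro}
u(x,t)=\Phi\Big(x_1-c_\sigma t+\tfrac32\log t-x_*-h^\sigma(\sigma^4t,\sigma^2x_2)\Big)+o(1),
\end{equation}
where $\Phi$ is the critical traveling wave, $c_\sigma$ and $x_*$ are deterministic, and $h^\sigma$ converges in law to the solution of
$$h_s=h_{yy}+h_y^2+\sqrt{\varrho/2}\,\dot W,\qquad \varrho=\int\E[\xi(0)\xi(x)]\,dx .$$
It follows that, as first $\sigma\to0$ and then $\sigma^4t\to\infty$, an initially flat front has fluctuations of size $(\sigma^4t)^{1/3}$ with the GOE Tracy-Widom law. To our knowledge this is the first proof that fronts of a reaction-diffusion equation in a time-independent random medium obey the KPZ equation. The case of fixed $\sigma$ and $t\to\infty$ is not treated here.

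When $\xi=0$, \eqref{intro} is Bramson's theorem \cite{Br}. A PDE proof was given by Nolen, Roquejoffre, and Ryzhik \cite{NRR}, and nonlocal versions are due to Graham \cite{Gr} and Roquejoffre \cite{Ro}. The logarithmic delay in periodic media was found by Hamel, Nolen, Roquejoffre, and Ryzhik \cite{HNRR}. In random media, limit laws for the front are known in one dimension, where the fluctuations are Gaussian and of order $\sqrt t$; see Nolen \cite{No} and Drewitz and Schmitz \cite{DS}. The latter paper also compares the front with that of the linearized equation, up to an error $O(\log t)$. An error of that size would be too large here, since the term $h^\sigma$ in \eqref{intro} is of order one.

The KPZ equation has been derived from particle systems by Bertini and Giacomin \cite{BG}, from directed polymers by Alberts, Khanin, and Quastel \cite{AKQ}, and from heat equations with smooth space-time noise in \cite{HP, GT}. In those models the noise decorrelates in time. Our medium is frozen, so the paths in the Feynman-Kac formula are not directed and can revisit it. A second difficulty is that the critical KPP wave has no spectral gap, and the usual formal reduction to an interface equation breaks down \cite{TS}.

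As in \cite{Z1}, we work with approximate correctors obtained from a discounted cell problem, but we need them with an error that is a high power of $\sigma$. We split the Green's function into long forward steps and short steps, and sum the short steps to a high order. This makes the problem directed. The device is related to the renewal decomposition of stretched polymers by Ioffe and Velenik \cite{IV}. We then use the corrector and its derivative in the decay rate to build barriers for \eqref{eq}. The use of this derivative comes from the periodic theory \cite{HNRR}. The barriers with a moving boundary, and the final comparison with the wave, are adapted from \cite{NRR}.

Section \ref{sec:ass} lists the hypotheses, and Section \ref{sec:main} contains the results and a formal derivation. The correctors are constructed in Section \ref{sec:cor}, and the nonlinear equation is treated in Section \ref{sec:conv}.

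\section{Assumptions}\label{sec:ass}
We write $\cL u=a\Delta u+\int J(y)[u(x-y)-u(x)]\,dy$ and assume that, for some $r\ge1$, one of the following holds:
\begin{equation}\label{A1}
\begin{cases}
a=0,\ J\in C_c^\infty(B(0,r)),\ J\ge0,\ J(0)>0,\ J\text{ even in each variable}&\text{(nonlocal case)},\\
a=1,\ J=0&\text{(local case)}.
\end{cases}
\end{equation}
The nonlinearity $f\in C^2([0,1])$ is extended by zero to $u>1$ and satisfies
\begin{equation}\label{A2}
\begin{cases}
f(0)=f(1)=0,\quad f>0\text{ in }(0,1),\quad f(u)/u\text{ is nonincreasing},\\
f'(0)=1,\quad f''(0)<0,\quad f'(1)<0.
\end{cases}
\end{equation}
The medium $\xi$ is a continuous random field on $\R^2$ such that
\begin{equation}\label{A3}
\begin{cases}
|\xi|\le1,\quad \E\xi(0)=0,\\
\text{the law of $\xi$ is invariant under translations and under }x_2\mapsto-x_2,\\
\text{the restrictions of $\xi$ to two sets at distance greater than 1 are independent.}
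\end{cases}
\end{equation}
A centered bounded function of a Poisson field of small radial bumps is an example. The initial datum is
\begin{equation}\label{A4}
u(x,0)=\mathbf 1_{\{x_1<h_0(\sigma^2x_2)\}},\qquad h_0\text{ bounded and Lipschitz}.
\end{equation}
We denote the solution by $u^\sigma$. It takes values in $[0,1]$.

For $\mu>0$ let $H(\mu)=a\mu^2+\int J(y)(e^{\mu y_1}-1)\,dy$, and define
$$
\cL_\mu w:=e^{\mu x_1}\cL(e^{-\mu x_1}w)-H(\mu)w=a\Delta w-2a\mu\,\partial_1w+\int J(y)e^{\mu y_1}[w(x-y)-w(x)]\,dy.
$$
The function $(1+H(\mu))/\mu$ has a nondegenerate minimum $c_*=H'(\mu_*)$ at a unique point $\mu_*$. We set
$$
D=\frac{H''(\mu_*)}2,\qquad \nu=a+\frac12\int J(y)e^{\mu_*y_1}y_2^2\,dy,\qquad \beta^2=\frac1{c_*}\int\E[\xi(0)\xi(x)]\,dx.
$$
For $\sigma=0$, \eqref{eq} has a decreasing traveling wave $\Phi(x_1-c_*t)$ with $\Phi(-\infty)=1$, which after a translation satisfies
\begin{equation}\label{tail}
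\Phi(z)=(1+o(1))\,ze^{-\mu_*z}\quad\text{as }z\to+\infty.
\end{equation}
This is classical in the local case. For the nonlocal case see \cite{CC} and \cite[Theorems 1.1, 1.2 and 1.6]{CDM}.

Let $\dot W$ be a space-time white noise, and let $\cZ$ be the It\^o solution of
\begin{equation}\label{she}
\cZ_s=\nu\cZ_{yy}+\beta\cZ\dot W,\qquad \cZ(0,y)=e^{\mu_*h_0(y)}.
\end{equation}
Almost surely $\cZ$ is continuous and strictly positive \cite{Mu}. The function $h=\mu_*^{-1}\log\cZ$ is, by definition, the Hopf-Cole solution of the KPZ equation
\begin{equation}\label{kpz}
h_s=\nu h_{yy}+\nu\mu_*h_y^2+\frac{\beta}{\mu_*}\dot W,\qquad h(0,\cdot)=h_0.
\end{equation}

\section{Main Result, Heuristic Derivation}\label{sec:main}
\begin{theorem}\label{main}
Assume \eqref{A1}-\eqref{A4}. There are deterministic speeds $c_\sigma=c_*+O(\sigma^2)$ independent of $h_0$, a constant $x_*$ depending only on $\cL$ and $f$, and random continuous functions $h^\sigma$ such that, with
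$$X_\sigma(t):=c_\sigma t-\frac3{2\mu_*}\log t+x_*,$$
the following hold as $\sigma\to0$.
\begin{enumerate}
\item $h^\sigma$ converges in law to the solution $h$ of \eqref{kpz}, for the topology of locally uniform convergence on $(0,\infty)\times\R$.
\item For every $T>1$, in probability,
$$
\sup_{1/T\le s\le T,\ |y|\le T,\ x_1\in\R}\Big|u^\sigma\big((x_1,\sigma^{-2}y),\sigma^{-4}s\big)-\Phi\big(x_1-X_\sigma(\sigma^{-4}s)-h^\sigma(s,y)\big)\Big|\to0.
$$
\end{enumerate}
\end{theorem}
The speed $c_\sigma$ is defined in \eqref{csigma}. To state two consequences, denote the centered position of the front by
$$\Gamma^\sigma(s,y):=\sup\{x_1: u^\sigma((x_1,\sigma^{-2}y),\sigma^{-4}s)\ge\Phi(0)\}-X_\sigma(\sigma^{-4}s).$$

\begin{corollary}\label{tw}
Let $h_0=0$, $\beta>0$, and $\theta=\beta^4s/(2\nu)$. As first $\sigma\to0$ and then $s\to\infty$, the random variable $2\theta^{-1/3}\big(\mu_*\Gamma^\sigma(s,0)+\theta/24\big)$ converges in law to the GOE Tracy-Widom distribution.
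\end{corollary}

The second consequence concerns compactly supported data in the scaling of \cite{Z1}, with $\varepsilon=\sigma^4$.

\begin{corollary}\label{compact}
Let $S_0\subset\{x_1\le0\}$ be a compact convex set whose boundary near the origin is the curve $x_1=-kx_2^2+o(x_2^2)$, with $k>0$. Replace \eqref{A4} by $u(\cdot,0)=\mathbf 1_{\sigma^{-4}S_0}$. Then the finite-dimensional distributions of $\Gamma^\sigma$ converge to those of the solution of \eqref{kpz} with $h_0(y)=-ky^2$.
\end{corollary}

We now explain formally where \eqref{kpz} comes from. Ahead of the front, \eqref{eq} is close to its linearization at $u=0$. The function $e^{\gamma t-\mu x_1}Z(x)$, with $\gamma=1+H(\mu)+\kappa$, solves the linearized equation if and only if
\begin{equation}\label{cell}
\cL_\mu Z+(\sigma\xi-\kappa)Z=0.
\end{equation}
This is the cell problem of \cite{Z1}, and $\log Z$ is the corrector. For $\mu=\mu_*$, the operator $\cL_\mu$ acts on slowly varying functions as $-c_*\partial_1+\nu\partial_2^2$, so $x_1$ plays the role of time. In the variables
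\begin{equation}\label{macro}
x=(c_*\sigma^{-4}s,\ \sigma^{-2}y),
\end{equation}
\eqref{cell} becomes $Z_s=\nu Z_{yy}+(\sigma^{-3}\xi-\sigma^{-4}\kappa)Z$, and $\sigma^{-3}\xi$ converges to $\beta\dot W$. With a suitable constant $\kappa$ of order $\sigma^2$ we should therefore obtain \eqref{she}.

The nonlinearity acts as an absorbing boundary at $z:=x_1-c_\sigma t\approx0$. The mass that survives stays at distances of order $\sqrt t$ from this boundary, so it does not feel the much smaller roughness of the front. This suggests that the two effects factor, so that $u\approx\alpha\,t^{-3/2}ze^{-\mu_*z}Z(x)$ for $1\ll z\ll\sqrt t$. Matching this with \eqref{tail} gives Theorem \ref{main}.

\section{Approximate Correctors}\label{sec:cor}
Let $\Lambda=\log(1/\sigma)$. We write $A\lesssim B$ for $A\le C\Lambda^CB$, and we call a quantity \emph{negligible} if it is $O(\sigma^k)$ for every $k$. We always take $\sigma$ small, and we fix $\epsilon=10^{-3}$ and $p=10^6$. The norm of $L^p$ of the probability space is $\|\cdot\|_p$. The parameter $\mu$ ranges over a compact neighborhood of $\mu_*$ in $(0,\infty)$, and a dot over a $\mu$-dependent object denotes $\partial_\mu$.

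Measures on $\R^2$ are identified with convolution operators, and $\|B\|$ is the total variation of $B$. We also use the norm
$$\|B\|_*:=\big\||B|*\mathbf 1_{[0,1]^2}\big\|_{L^2}.$$
It satisfies $\|B\|_*\le\min(\|B\|,\|B\|_{L^2})$ and $\|BB'\|_*\le\|B\|\|B'\|_*$. Moreover $\sum_Q|B|(Q)^2\le C\|B\|_*^2$ for any grid of unit squares $Q$.

We have $e^{t\cL_\mu}=p_t$, where $p_t$ is the law of a L\'evy process $S_t$ with mean $H'(\mu)te_1$. It is even in $z_2$, and $\dot p_t=(z_1-H'(\mu)t)p_t$. For a discount $m=\lambda\sigma^4$ with $\lambda_0\le\lambda\le\Lambda$, where $\lambda_0$ is a large constant, let
$$G=(m-\cL_\mu)^{-1}=\int_0^\infty e^{-mt}p_t\,dt.$$
We split $G$ into a forward part, a near part, and an error. Let $\ell=\Lambda^2$ and $R=201\ell$. Take a smooth cutoff $0\le\vartheta\le1$, even in $z_2$ and with $|\nabla\vartheta|\le C$, that is supported in $\{z_1\ge R,\ |z_2|\le2\ell\sigma^{-2}\}$ and equals 1 on $\{z_1\ge R+1,\ |z_2|\le\ell\sigma^{-2}\}$. Define
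$$
F=\vartheta G,\qquad N=(1-\vartheta)\mathbf 1_{[-\ell,R+1]\times[-\ell^2,\ell^2]}G,\qquad E=G-F-N.
$$
For a small constant $\eta_0>0$ we have $\int e^{-\mu z_1/2+\eta_0|z_2|}dp_t\le2e^{-ct}$. We also have $\int e^{\sigma^2|z_2|}dp_t\le2e^{C\sigma^4t}$. Chebyshev's inequality therefore gives
\begin{equation}\label{NE}
\|N\|+\|\dot N\|+\|\partial_mN\|+\|\partial_m\dot N\|\lesssim1,\qquad \int e^{\sigma^2|z_2|/2}\,d(|E|+|\dot E|)\ \text{ is negligible}.
\end{equation}
The first bound holds down to $m=0$. Finally, let $K(s,y)=\mathbf 1_{\{s>0\}}e^{-\lambda s}(4\pi\nu s)^{-1/2}e^{-y^2/4\nu s}$, and let $K_\sigma=c_*^{-1}\sigma^2K$, regarded as a function on $\R^2$ through \eqref{macro}.

\begin{lemma}\label{green}
\begin{enumerate}
\item If $B$ is a signed measure of total mass zero that is even in $z_2$, then $\|GB\|\le C\Lambda\int(1+|z|^2)\,d|B|$. Also $\|G\dot\cL_\mu\|\le C\Lambda$.
\item If $x$ and $(s,y)$ are related by \eqref{macro}, then
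$$\sigma\|F\|_*\le C\lambda^{-1/4},\qquad \sigma\|F(\cdot+x)-F\|_*\le C(|s|^{1/4}+|y|^{1/2}+\sigma^{1/2}).$$
The same bounds hold for $\dot F$, with an additional factor $C\Lambda$.
\item If $\lambda$ is fixed, $\sigma\to0$, and $\mu\to\mu_*$, then $\sigma\|F-K_\sigma\|_*\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $t\ge1$, $p_t$ is the sum of an atom of mass at most $e^{-ct}$ and a smooth density whose second derivatives have $L^1$ norm at most $C/t$. This is explicit in the local case, and is a standard local limit estimate in the nonlocal case. If the moments of orders 0 and 1 of $B$ vanish, Taylor's formula gives $\|p_tB\|\le C(1+t)^{-1}\int(1+|z|^2)\,d|B|$, and we integrate in $t$. Any $B$ as in (1) is the sum of such a measure and a multiple of $p_1-\delta_0$. The identity
$$G=\int_0^1e^{-mt}p_t\,dt+e^{-m}Gp_1$$
shows that $\|G(p_1-\delta_0)\|\le C$, which proves the first claim of (1). In the nonlocal case this claim applies to $B=\dot\cL_\mu$. In the local case $\dot\cL_\mu=-2\partial_1$, and we use the same identity together with $B=\partial_1p_1$.

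Let $\rho$ be a smooth radial probability density with compact support. By (1) and \eqref{NE}, $\|F-G\rho\|\lesssim1$, so it suffices to prove (2) and (3) for $G\rho$ in the $L^2$ norm. The Fourier transform of $G$ is $(m+\Psi(k))^{-1}$, where
$$\operatorname{Re}\Psi\ge c\min(|k|^2,1),\qquad \Psi=iH'(\mu)k_1+\nu_\mu k_2^2+O(k_1^2+|k|^3),\qquad \nu_{\mu_*}=\nu.$$
In particular $|m+\Psi|\ge c(m+|k_1|+k_2^2)$ for $|k|\le1$. We use Plancherel's theorem and rescale $k$ by $(\sigma^4/c_*,\sigma^2)$. Up to terms $O(\sigma^2)$ from $|k|\ge1$, the squares of the two quantities in (2) are bounded by constant multiples of
$$
\int\frac{dk}{(\lambda+|k_1|+k_2^2)^2}= C\lambda^{-1/2},\qquad\int\frac{|e^{i(k_1s+k_2y)}-1|^2}{(\lambda+|k_1|+k_2^2)^2}\,dk\le C(|s|^{1/2}+|y|).
$$
Since $\hat K=(\lambda+ik_1+\nu k_2^2)^{-1}$, dominated convergence gives (3). The bounds for $\dot F$ follow from $\dot G=(G\dot\cL_\mu)G$ and $\|\dot G-\dot F\|\lesssim1$.
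\end{proof}

Next we sum the near steps. For $|\kappa|\le\sigma$ let
$$V=\sigma\xi-\kappa,\qquad \Sigma=\sum_{j=0}^{100}V(NV)^j,\qquad \overline\Sigma=\E\Sigma .$$
By \eqref{A3}, $\overline\Sigma$ is convolution with a signed measure that is even in $z_2$ and supported in a ball of radius $\lesssim1$. Its total mass is $-\kappa+O(\sigma^2\Lambda^C)$. The derivatives of this mass in $\kappa$ and $\mu$ are $-1+O(\sigma\Lambda^C)$ and $O(\sigma^2\Lambda^C)$ respectively. We let $\kappa=\kappa(\mu)$ be the unique value for which the mass vanishes when $m=0$. Then $|\kappa|+|\dot\kappa|\lesssim\sigma^2$, and
$$\kappa=\sigma^2\int_0^\infty\!\!\int\E[\xi(0)\xi(z)]\,p_t(dz)\,dt+O(\sigma^3\Lambda^C).$$
With $\gamma(\mu)=1+H(\mu)+\kappa(\mu)$, let $\mu_\sigma$ minimize $\gamma(\mu)/\mu$. Then $|\mu_\sigma-\mu_*|\lesssim\sigma^2$, and we define
\begin{equation}\label{csigma}
c_\sigma:=\gamma(\mu_\sigma)/\mu_\sigma=\gamma'(\mu_\sigma)=c_*+\kappa(\mu_*)/\mu_*+O(\sigma^4\Lambda^C).
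\end{equation}

For $m>0$, both $\overline\Sigma$ and $\partial_\mu\overline\Sigma$ have total variation $\lesssim\sigma^2$. By \eqref{NE} and the choice of $\kappa$, their total masses are $\lesssim\sigma^2m$ in absolute value. Since $\|G\|=1/m$ and $\dot G=(G\dot\cL_\mu)G$, Lemma \ref{green}(1) and \eqref{NE} give
\begin{equation}\label{mean}
\|F\overline\Sigma\|+\|\dot F\overline\Sigma\|+\|F\partial_\mu\overline\Sigma\|\lesssim\sigma^2.
\end{equation}

The random part of $\Sigma$ is controlled by a martingale inequality. Let $\phi$ be one of the weights $\phi_j(x)=\exp(j\sigma^2\Lambda^{-3}x_2)$, $j=0,\pm1$. Let $\cX$ be the space of measurable random fields $Y$ that vanish for $x_1<0$, such that $Y(x)$ is determined by the restriction of $\xi$ to $\{z_1\le x_1-101\ell\}$, and
$$\|Y\|_\cX:=\sup_x\|Y(x)\|_p/\phi(x)<\infty.$$

\begin{lemma}\label{mart}
Let $B\in L^1(\R^2)$ be deterministic and supported in $\{|z_2|\le3\ell\sigma^{-2}\}$. Let $\Sigma'$ be either $\Sigma-\overline\Sigma-\sigma\xi$ or its derivative in $\mu$. For $Y\in\cX$,
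$$
\|B(\xi Y)(x)\|_p\le C\|B\|_*\|Y\|_\cX\,\phi(x),\qquad \|B\Sigma'Y(x)\|_p\lesssim\sigma^2\|B\|_*\|Y\|_\cX\,\phi(x).
$$
\end{lemma}
\begin{proof}
The weight $\phi$ varies by a bounded factor over all the points involved. Write $B(\xi Y)(x)=\sum_QI_Q$, where $Q=[i,i+1)\times[j,j+1)$ and $I_Q=B(\xi\mathbf 1_QY)(x)$. Fix the residues of $i$ and $j$ modulo 3, and order the corresponding squares lexicographically. The field $Y|_Q$ and all the earlier terms are determined by $\xi$ on a set at distance greater than 1 from $Q$. Hence the $I_Q$ are martingale differences. Burkholder's and Minkowski's inequalities bound the $L^p$ norm of their sum by $C(\sum\|I_Q\|_p^2)^{1/2}$. Since $\|I_Q\|_p\le C|B|(x-Q)\|Y\|_\cX\phi(x)$, the first estimate follows.

For the second, $B\Sigma'(\mathbf 1_QY)(x)$ is the integral of $Y|_Q$ against a centered random measure. Because $N$ is supported in $\{z_1\ge-\ell\}$, this measure is determined by $\xi$ on $Q^+\cap\{z_1\ge i-100\ell\}$, where $Q^+$ is a neighborhood of $Q$ of radius $\lesssim1$. It is dominated by a deterministic measure of mass $\lesssim\sigma^2|B|(x-Q^+)$. On the other hand, $Y|_Q$ is determined by $\xi$ on $\{z_1\le i+1-101\ell\}$. The same argument therefore applies, with residues modulo a sufficiently large integer $\lesssim1$.
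\end{proof}

The operator $F\Sigma$ maps $\cX$ to itself because $R=201\ell$. By Lemmas \ref{green} and \ref{mart} and \eqref{mean}, its operator norms satisfy
\begin{equation}\label{contr}
\|F\Sigma-\sigma F\xi\|_{\cX\to\cX}\lesssim\sigma,\qquad\|F\Sigma\|_{\cX\to\cX}\le C\lambda^{-1/4}\le\tfrac12,\qquad\|\partial_\mu(F\Sigma)\|_{\cX\to\cX}\lesssim1,
\end{equation}
once $\lambda_0$ is fixed large enough. Given a deterministic source $q$, we define
$$
Y=\sum_{j\ge0}(F\Sigma)^j(\mathbf 1_{\{x_1\ge0\}}Gq),\qquad Y_1=F\Sigma Y,\qquad Z=Gq+G\Sigma Y.
$$
Each factor $F\Sigma$ moves the support at least $101\ell$ to the right. Thus the series is locally finite, $Y_1=0$ for $x_1\le\ell$, and $Y=Gq+Y_1$ for $x_1\ge0$. The function $Z$ is continuous for $x_1>0$, and it lies in $W^{2,p}_{\rm loc}$ in the local case.

Let $\cA=m-\cL_\mu-V$. We have $(m-\cL_\mu)Z=q+\Sigma Y$ and $V+VN\Sigma=\Sigma+V(NV)^{101}$. Therefore
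\begin{equation}\label{resid}
Z=Gq+Y_1+(N+E)\Sigma Y,\qquad \cA Z=q-V(NV)^{101}Y-VE\Sigma Y\quad\text{for }x_1\ge0.
\end{equation}

We use three kinds of sources. In the first, $\rho_1$ is a smooth probability density supported in $(-2,-1)$.
\begin{enumerate}
\item[(a)] $\lambda=\lambda_0$, $\phi=1$, and $q=c_*\sigma^3\rho_1(\sigma^3x_1)e^{\mu_*h_0(\sigma^2x_2)}$.
\item[(b)] $\lambda=\lambda_0$, $\phi=1$, and $q=m$. Here $Gq=1$.
\item[(c)] $\lambda=\Lambda^{1/2}$, $\phi=\phi_j$, and $q=m\phi$. Here $Gq$ is a constant multiple $(1+o(1))\phi$ of $\phi$.
\end{enumerate}
In all cases $|Gq|\le C\phi$ and $|\nabla Gq|\le C\sigma^2\phi$. In case (a) this holds because $S_t$ spends an expected time $O(\sigma^{-3})$ in any vertical strip of width $\sigma^{-3}$. In that case $\dot Gq=(G\dot\cL_\mu)Gq$ satisfies the same bounds with a factor $C\Lambda$.

\begin{proposition}\label{corr}
Let $\mu=\mu_\sigma$. With probability tending to one, (1) and (2) below hold.
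\begin{enumerate}
\item For $|x|\le\sigma^{-7}$,
$$|Z|\le\sigma^{-\epsilon}\phi,\qquad \osc_{B(x,1/\sigma)}Z+a|\nabla Z(x)|\le\sigma^{1/3}\phi(x),\qquad |Z-Gq-Y_1|\le\sigma^{1/2}\phi,$$
and $|\cA Z-q|\le\sigma^{100}\phi$ if also $x_1\ge0$. In case (a) the same bounds hold for the $\mu$-derivatives of $Z$ and of $\cA Z-q$.
\item In case (c), $\phi/2\le Z\le2\phi$ for $|x_1|\le\Lambda\sigma^{-4}$ and $|x_2|\le\Lambda^6\sigma^{-2}$.
\end{enumerate}
Moreover, in case (a):
\begin{enumerate}
\item[(3)] $Gq=e^{\mu_*h_0(\sigma^2x_2)}+o(1)$ uniformly for $|x_1|\le r$. In the variables \eqref{macro}, $Z$ converges in law to $e^{-\lambda_0s}\cZ$, locally uniformly on $(0,\infty)\times\R$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{contr}, $\|Y\|_\cX\le C$, and in case (a) $\|\dot Y\|_\cX\lesssim1$. Suppose that $x-x'$ corresponds under \eqref{macro} to $(s,y)$ with $|s|,|y|\le1$. Lemmas \ref{green} and \ref{mart} and \eqref{mean} give
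\begin{equation}\label{mom}
\|Y_1(x)\|_p\le C\lambda^{-1/4}\phi(x),\qquad\|Y_1(x)-Y_1(x')\|_p\le C(|s|^{1/4}+|y|^{1/2}+\sigma^{1/2})\phi(x).
\end{equation}
In case (a) the same holds for $\dot Y_1$ with a factor $\Lambda^C$.

We also have the crude bound $\|\nabla F\|+\|\nabla\dot F\|\le\sigma^{-5}$. In the nonlocal case this holds because, away from the origin, $G$ is a constant multiple of the convolution of $G$ with $Je^{\mu y_1}$. It follows that $\nabla Y_1$, and $\nabla\dot Y_1$ in case (a), have $L^p$ norm at most $\sigma^{-5}\phi$. By Morrey's inequality, their oscillations over a square of side $\sigma^{10}$ have $L^p$ norm at most $C\sigma^5\phi$. It is thus enough to control $Y_1$ and $\dot Y_1$ on a grid of spacing $\sigma^{10}$.

In particular, for each unit square $Q$ the suprema of $|Y|/\phi$ and, in case (a), of $|\dot Y|$ over $Q$ have $L^p$ norm at most $\sigma^{-\epsilon/10}$. We insert this in \eqref{resid}, use \eqref{NE}, and take a union bound over squares and over pairs of grid points. This gives (1) apart from the gradient bounds, with $\sigma^{2/5}$ in place of $\sigma^{1/3}$. In the local case, the gradient bounds follow from interior estimates for the equation $\cL_\mu Z=mZ-q-\Sigma Y$ and for its derivative in $\mu$.

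Next apply dyadic chaining on a unit square of the $(s,y)$ plane, down to the grid above. By \eqref{mom}, level $j$ contributes at most $C4^{j/p}\min(\lambda^{-1/4},2^{-j/4}+\sigma^{1/2})$. Hence the supremum of $|Y_1|/\phi$ over the square has $L^p$ norm at most $C\lambda^{-1/8}$. In case (c), a union bound over $O(\Lambda^7)$ such squares proves (2). Summing over large $j$ only shows that $Y_1$ is asymptotically equicontinuous in probability as a function of $(s,y)$.

For (3) it remains to identify the finite-dimensional limits of $Y$. Since $Y(x)$ is computed from values of $Y$ to the left of $x$, we may restrict to bounded $s$. In the formula $Gq(x)=\int e^{-mt}\E q(x-S_t)\,dt$, times $t>\Lambda^2\sigma^{-4}$ give a negligible contribution. For smaller $t$ we have $\sigma^3|S_t\cdot e_1-H'(\mu)t|\le\sigma^{1/2}$, except with negligible probability. The central limit theorem for $S_t\cdot e_2$ then shows that
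$$Gq-\cY_0\to0,\qquad\text{where }\cY_0(s,\cdot)=e^{-\lambda_0s}e^{s\nu\partial_y^2}e^{\mu_*h_0},$$
uniformly for $x_1\ge-r$ and bounded $s$, with $\cY_0=e^{\mu_*h_0}$ for $s\le0$. By \eqref{contr} and \eqref{she}, $Y$ and $\cY=e^{-\lambda_0s}\cZ$ satisfy on $\{s\ge0\}$
$$
Y=\cY_0+\sigma F(\xi Y)+o(1)\ \text{ in }\cX,\qquad\cY=\cY_0+\beta K*(\cY\dot W).
$$
Increasing $\lambda_0$, we may assume that $\beta\|K\|_{L^2}\le1/2$, so both equations are contractions.

Given $\eta>0$, take a fine square grid in the $(s,y)$ plane. Replace $\cY_0$ by a function that is constant on cells and within $\eta$ of it. Replace $K(s-s',y-y')$ by a kernel that is constant on pairs of cells, vanishes unless $s-s'\ge c>0$ and $|s-s'|+|y-y'|\le C$, and is within $\eta$ of $K$ in $L^2(ds'dy')$ for every $(s,y)$. Replace $F$ by the same kernel, rescaled as in the definition of $K_\sigma$. By Lemma \ref{green}(3), Lemma \ref{mart}, and It\^o's isometry, the two solutions change by at most $C\eta+o(1)$ in mean square at each point.

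The new solutions are given at each point by one and the same polynomial in finitely many cell integrals, of $\sigma^{-3}\xi\,ds\,dy$ in the first case and of $\beta\dot W$ in the second. The first family of integrals converges in law to the second, by the central limit theorem for fields with finite range of dependence. Letting $\eta\to0$ finishes the proof.
\end{proof}

From now on $\mu=\mu_\sigma$ and $m=\lambda_0\sigma^4$, and $Z$ is the corrector of case (a). We write $P$ for the corrector of case (b), and $P_j$ for those of case (c), whose discount is $m'=\Lambda^{1/2}\sigma^4$. We work on the event of Proposition \ref{corr}, so the rest of the argument is deterministic.

Fix $T>1$, let $M=2c_*T$, and define
$$\cR_k=(0,kM\sigma^{-4})\times(-k\Lambda^5\sigma^{-2},k\Lambda^5\sigma^{-2}),\qquad k=1,2,3,4.$$
The \emph{rim} of a domain is the set of points outside it and within distance $r$ of it. This is where boundary inequalities must be checked in comparison arguments. The \emph{far rim} of a rectangle is the part of its rim in $\{x_1>0\}$. Since $\cA e^{\mu x_1}=(m+H(\mu)-V)e^{\mu x_1}>0$, the maximum principle holds for $\cA$ in bounded domains.

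\begin{lemma}\label{pos}
For $k=2,4$ there is a function $B_k$ such that $B_k\ge\sigma^{41}$ on $\cR_k$ and its rim, $B_k\ge\sigma^{-10}$ on the far rim, $\cA B_k\ge\sigma^{45}$ in $\cR_k$, and $B_k\le\sigma^{39}$ in $\cR_{k-1}$. Moreover $Z\ge\sigma^\epsilon$ in $\cR_3$.
\end{lemma}
\begin{proof}
By Proposition \ref{corr}, $|\cA P_j|\le3m'P_j$ in $\cR_4$. With $\eta_1=5m'/c_*$, the oscillation and gradient bounds give
$$\cA(e^{\pm\eta_1x_1}P_j)=e^{\pm\eta_1x_1}\big[\cA P_j\pm\eta_1(c_*+o(1))P_j\big].$$
Hence $\pm\cA(e^{\pm\eta_1x_1}P_j)\ge m'e^{\pm\eta_1x_1}P_j$. Since $e^{\eta_1x_1}\le e^{C\Lambda^{1/2}}$ in $\cR_4$, the function
$$
B_k=e^{\eta_1x_1}\big[\sigma^{40}P_0+\sigma^{-11}e^{-k\Lambda^2}(P_1+P_{-1})\big]+\sigma^{-11}e^{\mu(x_1-kM\sigma^{-4})}
$$
has the stated properties.

For $-r\le x_1\le0$ we have $Y_1=0$, so $Z$ is bounded below there by a positive constant. For a small constant $c>0$, the function $Z+B_4-ce^{-\eta_1x_1}P_0$ is therefore nonnegative on the rim of $\cR_4$. It is a supersolution for $\cA$ in $\cR_4$, because $q=0$ there. Hence it is nonnegative in $\cR_4$, and $Z\ge\frac c2e^{-C\Lambda^{1/2}}-\sigma^{39}\ge\sigma^\epsilon$ in $\cR_3$.
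\end{proof}

\section{Convergence of $u^\sigma$}\label{sec:conv}
We use three consequences of the facts that $f(u)/u$ is nonincreasing and $f(u)\le u$.
\begin{enumerate}
\item[(F1)] If $\bar u$ solves \eqref{eq} with $\sigma=0$, then for $t\ge t_0$ the function $e^{\sigma(t-t_0)}\bar u$ is a supersolution of \eqref{eq} and $e^{-\sigma(t-t_0)}\bar u$ is a subsolution.
\item[(F2)] The positive part $w$ of the difference between a subsolution and a supersolution, both nonnegative, satisfies $w_t\le\cL w+(1+\sigma)w$.
\item[(F3)] The sum of two nonnegative solutions is a supersolution.
\end{enumerate}
We begin with one-dimensional barriers. For $0<\delta\le1/100$ let
$$
g(\zeta,t)=\zeta t^{-3/2}e^{-\zeta^2/4Dt},\qquad g^\pm(\zeta,t)=(1\mp t^{-\delta})\,g(\zeta\pm t^\delta,t)\pm t^{-2}e^{-\zeta/\sqrt t}.
$$

\begin{lemma}\label{bar}
For every $C_0$, if $t$ is large and $\zeta\pm t^\delta\ge0$, then
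$$
\pm(g^\pm_t-Dg^\pm_{\zeta\zeta})\ge C_0t^{-3\delta}|g^\pm_{\zeta\zeta}|+C_0\sup_{|\zeta'-\zeta|\le C_0}|g^\pm_{\zeta\zeta\zeta}(\zeta',t)|+t^{-3}e^{-\zeta/\sqrt t}.
$$
\end{lemma}
\begin{proof}
Put $\theta=(\zeta\pm t^\delta)/\sqrt t$ and $k=t^{-3/2}e^{-\theta^2/4D}$, and evaluate $g$ at $\zeta\pm t^\delta$, so that $g=\sqrt t\,\theta k$. Since $g_t=Dg_{\zeta\zeta}$, the first term of $g^\pm$ contributes to the left side
$$\delta t^{-1-\delta}g+(1\mp t^{-\delta})\,\delta t^{\delta-1}(1-\theta^2/2D)k.$$
Suppose that $\theta\le\log t$. The negative part of this expression is $O(t^{\delta-3/2}\log t)g$, and the contribution of the same term to the right side is $O(t^{-1-3\delta}\log^2t)g+O(t^{-1}\log^4t)k$. This leaves a surplus of at least $\frac\delta4t^{\delta-1}k$. For $\theta\ge\log t$ all these contributions are $o(t^{-3}e^{-\theta})$.

The second term of $g^\pm$ contributes $t^{-3}e^{-\zeta/\sqrt t}(\theta/2-O(1))$ to the difference of the two sides. This suffices when $\theta$ exceeds a large constant. For bounded $\theta$ the deficit is $O(t^{-3})$, which is smaller than the surplus.
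\end{proof}

Let $\bar u(x_1,t)$ solve \eqref{eq} with $\sigma=0$ and initial datum $\mathbf 1_{\{x_1<0\}}$, and let $\bar v(z,t)=e^{\mu_*z}\bar u(z+c_*t,t)$. The next lemma is known in the local case \cite{NRR}; see \cite{Ro} for the nonlocal theory. We give a proof that covers both cases in the form we need.

\begin{lemma}\label{hom}
There is $\alpha>0$ such that the following hold for every $\delta\in(0,1/100]$ and every $A$. For large $t$, $\bar v\le C_\delta\,g^+$ on $\{z\ge-t^\delta/2\}$. As $t\to\infty$, $\bar v=(\alpha+o(1))g$ uniformly for $t^{\delta/2}\le z\le A\sqrt t$.
\end{lemma}
\begin{proof}
Let $\cM_0=\partial_t-\cL_{\mu_*}-c_*\partial_z$. Then $\cM_0\bar v=-\cN$, where $\cN=e^{\mu_*z}(\bar u-f(\bar u))$ and $0\le\cN\le Ce^{-\mu_*z}\bar v^2$. We also have $\cN\le\bar v\le\min(1,e^{\mu_*z})$.

By Taylor's formula and Lemma \ref{bar}, $\pm\cM_0g^\pm\ge t^{-3}e^{-z/\sqrt t}$ for $t\ge t_0$ and $z\pm t^\delta\ge0$. On the rim of $\{z>-t^\delta/2\}$ we have $\bar v\le e^{\mu_*z}\le g^+$, and at time $t_0$ we have $\bar v\le Ce^{-z}$ for $z\geq 0$. Comparison gives the first claim.

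In $\{z>t^\delta\}$, the function $\bar v$ is a supersolution and $g^-$ a subsolution for $\cM_0+Ce^{-\mu_*z}$. Moreover $g^-<0$ on the rim, and $g^-(\cdot,t_0)$ is positive only on a bounded set. Hence
\begin{equation}\label{low}
\bar v\ge cg^-\quad\text{for }z\ge t^\delta,\ t\ge t_0.
\end{equation}

The upper bound holds for arbitrarily small $\delta$. It therefore gives, for each $\theta\in(0,1/2)$ and $t\ge1$,
$$\int\bar v\,dz\le Ct^{-1/2},\qquad\int(1+|z|)\cN\,dz\le Ct^{\theta-3/2}.$$
For the second estimate, use $\cN\le\bar v$ for $|z|\le C\log t$ and $\cN\le Ce^{-\mu_*|z|}$ elsewhere.

Let $\hat v=\int e^{ikz}\bar v\,dz$ and $\omega=\min(k^2,1)$. Then $\hat v_t=-\psi\hat v-\hat\cN$, where $\operatorname{Re}\psi=Dk^2+O(k^4)$, $\operatorname{Re}\psi\ge c\omega$, and $|\operatorname{Im}\psi|\le C|k|^3$. Duhamel's formula on $[t/2,t]$ gives $|\hat v|\le Ct^{\theta-3/2}/\omega$. Hence $b=k^{-1}\operatorname{Im}\hat v$ satisfies
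$$b_t+(\operatorname{Re}\psi)\,b=e(k,t),\qquad|e(k,t)|\le C(1+k^2)(1+t)^{\theta-3/2},$$
where $e$ is continuous in $k$. Duhamel's formula and dominated convergence now give a constant $\alpha_0$ such that
$$
b(k/\sqrt t,t)\to\alpha_0e^{-Dk^2},\qquad|b(k,t)|\le C(1+k^2)\big(e^{-ct\omega}+t^{\theta-3/2}/\omega\big).
$$

Let $w=\rho*\bar v$, where $\rho$ is an even mollifier, and let $\alpha=\alpha_0/(2\sqrt\pi D^{3/2})$. Using $|\sin kz|\le\min(|k|z,1)$, we obtain, uniformly for $z>0$,
$$
w(z,t)-w(-z,t)=\frac1\pi\int k\sin(kz)\,b\,\hat\rho\,dk=\alpha g(z,t)+o(zt^{-3/2})+O\big(t^{\theta-3/2}\log(2+z)\big).
$$
Take $\theta<\delta/2$ and note that $w(-z,t)\le Ce^{-\mu_*z}$. This proves the second claim with $w$ in place of $\bar v$. Since $\bar u$ is monotone in $x_1$, we have $e^{-2\mu_*\eta}w(z+\eta,t)\le\bar v(z,t)\le e^{2\mu_*\eta}w(z-\eta,t)$ when $\rho$ is supported in $[-\eta,\eta]$. The claim follows as $\eta\to0$. Finally, $\alpha>0$ by \eqref{low}.
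\end{proof}

We return to the random medium. Write $u=u^\sigma$ and
$$z=x_1-c_\sigma t,\qquad v=e^{\mu z-mt}u.$$
By \eqref{csigma} and the definition of $\cA$,
\begin{equation}\label{veq}
-Cuv\le(\partial_t+\cA)v\le0.
\end{equation}

\begin{lemma}\label{crude}
We have $v\le Ce^{2\sigma t}$ everywhere, and $v\le C\sigma^{-\epsilon}$ in $\cR_3\times[0,T\sigma^{-4}]$.
\end{lemma}
\begin{proof}
The first bound follows from $\cA1\ge-2\sigma$. For the second, consider the rectangle $(0,\sigma^{-5})\times(-\sigma^{-6},\sigma^{-6})$ and the function $B=e^{\mu(x_1-\sigma^{-5}/2)/2}\cosh(\eta_0x_2)$. For small $\eta_0$ we have $\cA B>0$. Moreover $B\ge e^{c\sigma^{-5}}$ on the far rim, and $B\le1$ in $\cR_3$. By Proposition \ref{corr}, $\cA P>0$ and $|P|\le\sigma^{-\epsilon}$ in the rectangle, and $P\ge1/2$ where $x_1\le\ell$. The maximum principle gives $P+B\ge0$.

Now $v\le C(P+B)$ at $t=0$. The same holds on the far rim by the first bound, and on the rest of the rim because $v\le1$ for $x_1\le0$. Comparison gives $v\le C(P+B)$ in the whole rectangle.
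\end{proof}

The next proposition is the factorization predicted in Section \ref{sec:main}. We fix $\delta=1/100$ and $\tau=\sigma^{-1/2}$.

\begin{proposition}\label{fact}
As $\sigma\to0$, $v=(\alpha+o(1))\,Z(x)\,zt^{-3/2}$ uniformly for $x\in\cR_1$, $\tau\le t\le T\sigma^{-4}$, and $\sigma^{-1/20}\le z\le\sigma^{-1/5}$.
\end{proposition}
\begin{proof}
\emph{Step 1: a corrected coordinate.} In $\cR_3$ let $\chi=-\dot Z/Z$ and $\zeta=z+\chi$. By Proposition \ref{corr} and Lemma \ref{pos}, $|\chi|\le\sigma^{-2\epsilon}$. The oscillations of $\chi$ and $\log Z$ on balls of radius $r$ are at most $\sigma^{1/4}$, and so are their gradients in the local case. Define $\cM$ by $(\partial_t+\cA)(Zw)=w\cA Z+Z\cM w$, that is,
$$
\cM w=w_t-a\Delta w-2a\Big(\frac{\nabla Z}Z-\mu e_1\Big)\cdot\nabla w-\int J(y)e^{\mu y_1}\frac{Z(x-y)}{Z(x)}[w(x-y)-w(x)]\,dy.
$$
For every $\mu$ we have
$$(\partial_t-\cL-1-\sigma\xi)\big(e^{(\gamma+m)t-\mu x_1}Z\big)=e^{(\gamma+m)t-\mu x_1}\cA Z.$$
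We differentiate in $\mu$ and use $\gamma'(\mu_\sigma)=c_\sigma$. The result is $(\partial_t+\cA)(Z\zeta)=z\cA Z-\partial_\mu(\cA Z)$, so that $\cM\zeta=O(\sigma^{99})$ in $\cR_2$. For a smooth function $k(\zeta,t)$, Taylor's formula then gives
$$
\cM k=k_t+O(\sigma^{99})k_\zeta-\big(D+O(\sigma^{1/4})\big)k_{\zeta\zeta}+O\Big(\sup_{|\zeta'-\zeta|\le2r}|k_{\zeta\zeta\zeta}|\Big).
$$
For $\tau\le t\le2T\sigma^{-4}$ we have $\sigma^{1/4}\le t^{-3\delta}$, so Lemma \ref{bar} applies. For small $\eta>0$ define
$$
v^\pm=Z\big[(\alpha\pm\eta)g^\pm(\zeta,t)\pm\eta g^+(\zeta,t+\tau)\big]\pm B_2,
$$
and let $\Omega^+$ and $\Omega^-$ be the subsets of $\cR_2\times(\tau,T\sigma^{-4}]$ where $\zeta>-t^\delta/2$ and $\zeta>t^\delta$ respectively. The errors $O(\sigma^{98})$ are absorbed by $\cA B_2\ge\sigma^{45}$, and therefore
$$\pm(\partial_t+\cA)v^\pm\ge\sigma^{46}\quad\text{in }\Omega^\pm.$$

\emph{Step 2: the initial layer.} We claim that at time $\tau$ we have $v\le v^+$ where $\zeta\ge-\tau^\delta/2$, and $v\ge v^-$ where $\zeta\ge\tau^\delta$. Negligible errors are harmless, since $B_2\ge\sigma^{41}$.

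If $z\ge\tau$, then $v$ is negligible. This follows by comparing $u$ with the exponential supersolution of the linearized equation with decay rate $\mu+\tau^{-1/2}$. The positive part of $Zg^-$ is negligible there too, so we may assume that $z\le\tau$. Proposition \ref{corr} then gives $Z(x)=(1+o(1))e^{\mu_*h_0(y)}$, where $y=\sigma^2x_2$.

On the strip $|x_2'-x_2|\le1/\sigma$, the initial datum lies between the flat steps located at $h_0(y)\pm\sigma^{1/2}$. By (F1) and (F2), $u(x,\tau)$ lies between the two numbers
$$e^{\pm\sigma\tau}\bar u\big(x_1-h_0(y)\mp\sigma^{1/2},\tau\big)\pm Ce^{C\tau-1/\sigma-\mu x_1}.$$
Here the error term comes from comparison with a multiple of $e^{Ct-1/\sigma-\mu x_1'}\cosh(x_2'-x_2)$. Up to negligible errors, $v/Z$ thus lies between two quantities of the form $(1+o(1))\bar v(z',\tau)$, with $z'=\zeta+O(\sigma^{-2\epsilon})$. Note that $\sigma^{-2\epsilon}=o(\tau^{3\delta/4})$. There are three ranges to consider.
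\begin{itemize}
\item Let $-\tau^\delta/2\le\zeta\le\tau^{3\delta/4}$. Only the upper bound is needed. Lemma \ref{hom} with exponent $\delta/2$, together with $\bar v\le e^{\mu_*z}$, gives $\bar v(z',\tau)=o(\tau^{\delta-3/2})=o(g^+(\zeta,2\tau))$.
\item Let $\zeta\ge A\sqrt\tau$, where $A=A(\eta)$ is large. Both $\bar v(z',\tau)\le Cg^+(z',\tau)$ and $\alpha g^-(\zeta,\tau)$ are at most $\frac\eta2g^+(\zeta,2\tau)$.
\item In the remaining range, Lemma \ref{hom} gives $\bar v(z',\tau)=(\alpha+o(1))g(\zeta,\tau)$. There we also have $g\le(1+o(1))g^+$ and, where $\zeta\geq\tau^\delta$, $g^-\le(1+o(1))g$.
\end{itemize}
This proves the claim.

\emph{Step 3: comparison.} The domains $\Omega^\pm$ stay away from $\{x_1\le r\}$. On the far rim of $\cR_2$ we have $v^-\le0\le v\le v^+$, by Lemmas \ref{pos} and \ref{crude}. On the rest of the rim of $\Omega^+$, $v\le e^{\mu z}$ is negligible, so $v\le B_2\le v^+$. On the rest of the rim of $\Omega^-$ we have $v^-<0$. Inside $\Omega^-$, Lemma \ref{crude} shows that $uv$ is negligible. By \eqref{veq} and the comparison principle, $v\le v^+$ in $\Omega^+$ and $v\ge v^-$ in $\Omega^-$.

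In the range of the proposition we have $t^\delta+|\chi|=o(z)$ and $z=o(\sqrt t)$, and $B_2\le\sigma^{39}$. Hence $v^\pm=(\alpha+O(\eta)+o(1))Zzt^{-3/2}$ there. Since $\eta$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Define
$$x_*=\frac{\log\alpha}{\mu_*},\qquad h^\sigma(s,y)=\frac1{\mu_*}\log\Big(e^{\lambda_0s}\max\big\{Z(c_\sigma\sigma^{-4}s,\sigma^{-2}y),\sigma\big\}\Big).$$
Part (1) follows from Proposition \ref{corr}(3), the convergence $c_\sigma\to c_*$, and the positivity of $\cZ$.

For part (2), fix $(s,y)$ as in the statement. All the estimates below are uniform in this choice. Let $t_1=\sigma^{-4}s$, $L=\sigma^{-1/10}$, $t_0=t_1-L^4$, and
$$z'=x_1-X_\sigma(t_1)-h^\sigma(s,y)-c_*(t-t_1).$$
For $t_0\le t\le t_1$ we have $z'=z+O(\Lambda)$. Suppose in addition that $L\le z'\le L+r$ and $|x_2-\sigma^{-2}y|\le1/(2\sigma)$. Then $Z(x)=(1+o(1))Z(c_\sigma t_1,\sigma^{-2}y)$, by the oscillation bound and Lemma \ref{pos}. Proposition \ref{fact} and \eqref{tail} therefore give
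$$u=e^{mt-\mu z}v=(1+o(1))z'e^{-\mu_*z'}=(1+o(1))\Phi(z').$$
For fixed $\eta>0$ it follows that $\Phi^-\le u\le\Phi^+$ on this set, where $\Phi^\pm=e^{\pm\sigma(t-t_0)}\Phi(z'\mp\eta)$.

Let $w$ be $(u-\Phi^+)_+$ or $(\Phi^--u)_+$, so that $0\le w\le1$. By (F1) and (F2), $e^{\mu_*z'-\sigma(t-t_0)}w$ is a subsolution for $\partial_t-\cL_{\mu_*}$. Run the process generated by $\cL_{\mu_*}$ backward in time from $((x_1,\sigma^{-2}y),t_1)$. Stop it at time $t_0$, or when it leaves $\{|z'|<L,\ |x_2-\sigma^{-2}y|<1/(4\sigma)\}$.

Along this process $z'$ is a centered L\'evy process. The subsolution vanishes at an exit with $z'\ge L$, and it is at most $e^{-\mu_*L}$ at an exit with $z'\le-L$. The remaining possibilities are a lateral exit and survival for time $L^4$. They have probability at most $Ce^{-cL^2}$, and there the subsolution is at most $Ce^{\mu_*L}$. Hence $w\le Ce^{-\mu_*(z'+L)}$ at time $t_1$ for $|z'|\le L$ and $x_2=\sigma^{-2}y$. Since $\sigma L^4\to0$ and $\eta$ is arbitrary, $u-\Phi(z')\to0$ uniformly for $-L/2\le z'\le L$.

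For $z'\ge L$, Lemma \ref{crude} shows that $u\to0$. It remains to prove that $u\to1$ for $z'\le-L/2$. We use the hair-trigger effect (see \cite{AW, Al}) in the following form: there is $R_0$ such that, if $u(\cdot,t)\ge e^{-A}$ on $B(x,R_0)$ with $A\geq1$, then $u(x,t')\ge1-\eta$ for all $t'\ge t+CA+C_\eta$. To see this, compare with the homogeneous equation with reaction $f/2$. That equation has a compactly supported subsolution which grows like $e^{t/4}$ until it reaches a fixed size, and its solutions with nontrivial data tend to 1 locally uniformly.

If $x_1\le2c_*\tau$, then $u(\cdot,\tau)\ge e^{\tau\cL}u(\cdot,0)\ge e^{-C\tau}$ on $B(x,R_0)$, and $\tau=o(t_1)$. Otherwise, choose $t$ so that $x_1-c_\sigma t=2\sigma^{-1/20}$. Then $t\ge\tau$ and $t_1-t\ge cL$, and Proposition \ref{fact} gives $u(\cdot,t)\ge\exp(-C\sigma^{-1/20})$ on $B(x,R_0)$. Since $\sigma^{-1/20}=o(L)$, in both cases $u(x,t_1)\to1$.
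\end{proof}

\begin{proof}[Proof of Corollary \ref{tw}]
By Theorem \ref{main} and the strict monotonicity of $\Phi$, $\mu_*\Gamma^\sigma(s,0)$ converges in law to $\log\cZ(s,0)$. By scaling, this has the law of $\log\tilde\cZ(\theta,0)$, where $\tilde\cZ_\theta=\frac12\tilde\cZ_{yy}+\tilde\cZ\dot W$ and $\tilde\cZ(0,\cdot)=1$. The KPZ equation converges to the KPZ fixed point \cite{QS, Vi, Wu}. For flat data this means that $2^{1/3}\theta^{-1/3}(\log\tilde\cZ(\theta,0)+\theta/24)$ converges in law to $\sup_y(\mathrm{Airy}_2(y)-y^2)$. By \cite{Jo}, this supremum is $2^{-2/3}$ times a GOE Tracy-Widom variable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{compact}]
Fix $A,\eta>0$ and let $h_A(y)=\max(-ky^2,-A)$. Let $u^\pm$ and $u^\flat$ be the solutions with data \eqref{A4} for $h_0=h_A\pm\eta$ and $h_0=-A$ respectively. For small $\sigma$, the initial data satisfy $u\le u^+$ and $u^-\le u+u^\flat$. By (F3), these inequalities hold at all times.

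Let $h_A^\sigma$ and $h_\flat^\sigma$ be the functions of Theorem \ref{main} for the data $h_A$ and $0$. Since $Z$ is linear in $q$, adding a constant to $h_0$ adds the same constant to $h^\sigma$, with probability tending to one. With $\tilde x=x_1-X_\sigma(t)$, Theorem \ref{main} therefore gives
$$
\Phi(\tilde x-h^\sigma_A+\eta)-\Phi(\tilde x+A-h^\sigma_\flat)-o(1)\le u\le\Phi(\tilde x-h^\sigma_A-\eta)+o(1).
$$
The solutions of \eqref{she} for the data $h_A$, $-ky^2$, and $0$ satisfy $0\le\cZ_A-\cZ\le e^{-\mu_*A}\cZ_\flat$. So the limit in law of $h^\sigma_A$ converges to $h$ as $A\to\infty$. For large $A$, the subtracted term is then small at $\tilde x=h_A^\sigma-2\eta$ with probability close to one. On that event $|\Gamma^\sigma-h_A^\sigma|\le2\eta$. We conclude by letting $\sigma\to0$, then $A\to\infty$, and then $\eta\to0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AKQ} T. Alberts, K. Khanin, and J. Quastel. The intermediate disorder regime for directed polymers in dimension $1+1$. \emph{Ann. Probab.} 42, 2014.
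\bibitem{Al} M. Alfaro. Fujita blow up phenomena and hair trigger effect: the role of dispersal tails. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 34, 2017.
\bibitem{AW} D. G. Aronson and H. F. Weinberger. Multidimensional nonlinear diffusion arising in population genetics. \emph{Adv. Math.} 30, 1978.
\bibitem{At} S. Atis et al. Experimental evidence for three universality classes for reaction fronts in disordered flows. \emph{Phys. Rev. Lett.} 114, 2015.
\bibitem{BG} L. Bertini and G. Giacomin. Stochastic Burgers and KPZ equations from particle systems. \emph{Comm. Math. Phys.} 183, 1997.
\bibitem{Br} M. Bramson. Convergence of solutions of the Kolmogorov equation to travelling waves. \emph{Mem. Amer. Math. Soc.} 44, 1983.
\bibitem{CC} J. Carr and A. Chmaj. Uniqueness of travelling waves for nonlocal monostable equations. \emph{Proc. Amer. Math. Soc.} 132, 2004.
\bibitem{CDM} J. Coville, J. D\'avila, and S. Mart\'inez. Nonlocal anisotropic dispersal with monostable nonlinearity. \emph{J. Differential Equations} 244, 2008.
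\bibitem{DS} A. Drewitz and L. Schmitz. Invariance principles and log-distance of F-KPP fronts in a random medium. arXiv:2102.01047.
\bibitem{ES} L. C. Evans and P. E. Souganidis. A PDE approach to geometric optics for certain semilinear parabolic equations. \emph{Indiana Univ. Math. J.} 38, 1989.
\bibitem{Gr} C. Graham. The Bramson correction for Fisher-KPP equations with nonlocal diffusion. arXiv:2005.04524.
\bibitem{GT} Y. Gu and L.-C. Tsai. Another look into the Wong-Zakai theorem for stochastic heat equation. \emph{Ann. Appl. Probab.} 29, 2019.
\bibitem{HP} M. Hairer and \'E. Pardoux. A Wong-Zakai theorem for stochastic PDEs. \emph{J. Math. Soc. Japan} 67, 2015.
\bibitem{HNRR} F. Hamel, J. Nolen, J.-M. Roquejoffre, and L. Ryzhik. The logarithmic delay of KPP fronts in a periodic medium. \emph{J. Eur. Math. Soc.} 18, 2016.
\bibitem{IV} D. Ioffe and Y. Velenik. Crossing random walks and stretched polymers at weak disorder. \emph{Ann. Probab.} 40, 2012.
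\bibitem{Jo} K. Johansson. Discrete polynuclear growth and determinantal processes. \emph{Comm. Math. Phys.} 242, 2003.
\bibitem{KPZ} M. Kardar, G. Parisi, and Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56, 1986.
\bibitem{LS} P.-L. Lions and P. E. Souganidis. Homogenization of ``viscous'' Hamilton-Jacobi equations in stationary ergodic media. \emph{Comm. Partial Differential Equations} 30, 2005.
\bibitem{MS} A. J. Majda and P. E. Souganidis. Large scale front dynamics for turbulent reaction-diffusion equations with separated velocity scales. \emph{Nonlinearity} 7, 1994.
\bibitem{Mu} C. Mueller. On the support of solutions to the heat equation with noise. \emph{Stochastics Stochastics Rep.} 37, 1991.
\bibitem{No} J. Nolen. A central limit theorem for pulled fronts in a random medium. \emph{Netw. Heterog. Media} 6, 2011.
\bibitem{NRR} J. Nolen, J.-M. Roquejoffre, and L. Ryzhik. Convergence to a single wave in the Fisher-KPP equation. \emph{Chin. Ann. Math. Ser. B} 38, 2017.
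\bibitem{Pr} N. Provatas, T. Ala-Nissila, M. Grant, K. R. Elder, and L. Pich\'e. Scaling, propagation, and kinetic roughening of flame fronts in random media. \emph{J. Stat. Phys.} 81, 1995.
\bibitem{QS} J. Quastel and S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36, 2023.
\bibitem{Ro} J.-M. Roquejoffre. \emph{The Dynamics of Front Propagation in Nonlocal Reaction-Diffusion Equations}. Springer, 2024.
\bibitem{TS} G. Tripathy and W. van Saarloos. Fluctuation and relaxation properties of pulled fronts: a scenario for nonstandard Kardar-Parisi-Zhang scaling. \emph{Phys. Rev. Lett.} 85, 2000.
\bibitem{Vi} B. Vir\'ag. The heat and the landscape I. arXiv:2008.07241.
\bibitem{Wu} X. Wu. The KPZ equation and the directed landscape. arXiv:2301.00547.
\bibitem{Z1} Y. Zhang. Asymptotic behavior of a nonlocal KPP equation with an almost periodic nonlinearity. arXiv:1411.5095.
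\bibitem{Z2} Y. Zhang. Asymptotic behavior of a nonlocal KPP equation with a stationary ergodic nonlinearity. arXiv:1411.5423.
\end{thebibliography}
\end{document}
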